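\documentclass[preprint,pre,eqsecnum]{revtex4}
\usepackage[centertags]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newcommand{\e}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\begin{document}

\title{Ground-state energy and quasi-particle spectrum of a dilute single-component Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a dilute gas of identical fermions with a repulsive interaction of range $R$ in the thermodynamic limit. We prove the conjectured four-term expansion of its ground-state energy, which contains the $p$-wave effective range and the term of second order in the scattering volume. Only the first two terms had been established. The relative error is $O((k_FR)^7)$ uniformly in the potential, and hard spheres are included. For bounded potentials we also construct quasi-particle operators. With them we prove that the spectral function of the exact ground state concentrates, on average over momenta, on the $p$-wave Fermi-liquid dispersion, within a window much narrower than the interaction shift.
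\end{abstract}
\maketitle

\section{INTRODUCTION}

Fermionic atoms in a single spin state cannot collide in the $s$-wave. An ultracold gas of such atoms interacts very weakly, and it is a natural testing ground for the passage from a microscopic Hamiltonian to a ground-state energy and a set of quasi-particles. Ghosh, Sinha and Ray \cite{GSR} approached this problem with the fermionic coherent states of Cahill and Glauber \cite{CG}. Replacing one mode by a Grassmann number, they obtained a purely kinetic ground-state energy and the spectrum $\hbar^2k^2/2m+2\rho g$, with $g$ an $s$-wave coupling. This replacement is not a controlled approximation. A single mode holds at most one fermion, and a momentum-independent interaction between identical fermions vanishes identically. The leading effect of the interaction comes from $p$-wave scattering.

Perturbation theory predicts a four-term expansion of the energy in the $p$-wave scattering length $a$ and the effective range, as well as a shift of the effective mass \cite{EA,DZ}. Both have been compared with Monte Carlo data \cite{BTP}. The strongest rigorous results are due to Lauritsen and Seiringer, who state the four-term expansion as a conjecture in Ref.~\cite{LSlow}. They proved the first three terms as an upper bound, with relative error $(k_Fa)^{5+1/7}$ up to logarithms \cite{LSup}. They proved the first two terms as a lower bound, with relative error $(k_Fa)^{3+3/10}$ up to a logarithm for integrable potentials, and $o((k_Fa)^3)$ for hard spheres \cite{LSlow}. For two spin components the Huang--Yang formula is now known for square-integrable potentials \cite{GHNS}, but there the whole equal-spin interaction is smaller than the error term. One-body observables of that gas have been computed in a trial state \cite{BGLL}. We know of no rigorous determination of the quasi-particle energies of the three-dimensional dilute gas above its exact ground state.

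In the present study we prove the four-term expansion for every repulsive radial potential of finite range, and we derive the quasi-particle spectrum for bounded potentials. Several ingredients come from earlier work. The unitary dressing of pairs follows Refs.~\cite{FGHP,LSlow}, and the completion of a square in the potential energy follows Refs.~\cite{FS,Brooks,GHNS}. Rigorous second-order perturbation theory around a Fermi sea appears, in a mean-field limit, in Ref.~\cite{HPR}. We add three things. The square is completed with a local $p$-wave pair field, so that a single effective Hamiltonian serves for both bounds. The core of the potential is restored by a trace-preserving operation that leaves the scattering solution untouched and discards a few particles. This refines localization in Fock space \cite{Lewin} and takes the place of a cluster expansion. Lastly, the remainder in the energy estimate is used to close the equation of motion of the field.

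Section~II defines the model and states the results. In Sec.~III we relate the gas to one with a weak and smooth interaction. In Sec.~IV we calculate its energy order by order and then derive the quasi-particle spectrum. Section~V contains our conclusions.

\section{Dilute single-component Fermi gas}

We take $\hbar=2m=1$ and work in a periodic cube $\Lambda$ of side $L$. With the field $\psi_x=L^{-3/2}\sum_ke^{ik\cdot x}a_k$ the Hamiltonian is
\begin{equation}
H=H_0+\hat V=\sum_kk^2a_k^\dag a_k+\frac12\iint V(x-y)\,\psi_x^\dag\psi_y^\dag\psi_y\psi_x\,dx\,dy .
\end{equation}
The potential is radial and measurable, takes values in $[0,\infty]$, and vanishes for $|r|>R$. Let $e(\rho)$ be the ground-state energy per volume in the thermodynamic limit, and let $k_F=(6\pi^2\rho)^{1/3}$. Let $\Omega_L(\mu)$ be the lowest eigenvalue of $H-\mu N$ on Fock space, divided by $L^3$. It is standard \cite{Ruelle} that $e$ and $\Omega=\lim_L\Omega_L$ exist and that
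\begin{equation}\label{legendre}
e(\rho)=\sup_\mu\,[\Omega(\mu)+\mu\rho].
\end{equation}

The $p$-wave scattering length $a$ is defined by the regular solution of
\begin{equation}\label{scat}
(s^4f')'=\tfrac12s^4Vf,\qquad f(s)=1-a^3/s^3\quad(s\ge R).
\end{equation}
The effective range is defined by the expansion $p^3\cot\delta_1=-3/a^3-p^2/(2R_{\rm eff})+\dots$ of the phase shift. By Ref.~\cite{LSup} it is given by the first integral in
\begin{equation}\label{bdef}
b\equiv\frac{a^6}{R_{\rm eff}}=\frac1{10\pi}\int r^4\Big(f'^2+\frac12Vf^2\Big)d^3r
=\frac1{20\pi}\int r^4Vf\,d^3r+\frac1{2\pi}\int r^2(1-f)^2d^3r .
\end{equation}
The second form follows from Eq.~\eqref{scat} by partial integration. For unbounded $V$, the quantities $f$, $a$ and $b$ are the limits of those of $\min(V,n)$. A hard sphere has $a=R$ and $b=18R^5/5$. The conjectured energy density is
\begin{equation}\label{estar}
e_*(\rho)=\rho k_F^2\left[\frac35+\frac{2}{5\pi}a^3k_F^3-\frac{1}{35\pi}\,b\,k_F^5+\frac{2066-312\ln2}{10395\pi^2}\,a^6k_F^6\right].
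\end{equation}
Our small parameter is $\e=k_FR$, and we write $\cL=|\ln\e|$.

\begin{theorem}
There are universal constants $C$ and $\e_0>0$ such that, for every potential as above and all $\e\le\e_0$,
\begin{equation}
|e(\rho)-e_*(\rho)|\le C\rho k_F^2\,\e^7 .
\end{equation}
\end{theorem}

To describe the excitations, let $\mu=e_*'(\rho)$, and let $\Psi$ be any ground state of $H-\mu N$ with definite particle number and total momentum. Put $\cK=H-\mu N-L^3\Omega_L(\mu)\ge0$. The spectral function at momentum $k$ is the probability measure $\nu_k$ given by
\begin{equation}
\int g\,d\nu_k=\langle a_k^\dag\Psi,g(\mu+\cK)a_k^\dag\Psi\rangle+\langle a_k\Psi,g(\mu-\cK)a_k\Psi\rangle .
\end{equation}
We compare it with the quasi-particle energy
\begin{equation}\label{omega}
\omega_k=k^2+4\pi a^3\rho\Big(k^2+\frac35k_F^2\Big).
\end{equation}

\begin{theorem}
Let $V\le v_0R^{-2}$. For small $\e$, all sufficiently large $L$ and every $\Gamma>0$,
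\begin{equation}
\frac1{\rho L^3}\sum_{|k|\le2k_F}\nu_k\big(\{\omega:|\omega-\omega_k|>\Gamma k_F^2\}\big)\le C(v_0)\Big(\e^3+\frac{\e^7\cL}{\Gamma^2}\Big).
\end{equation}
\end{theorem}

For a fixed nonzero potential the shift $\omega_k-k^2$ is of order $\e^3k_F^2$. The choice $\Gamma=\e^{13/4}$ therefore resolves it, and leaves a weight $O(\e^{1/2}\cL)$ outside the window.

From now on $k_F=1$, so that $R=\e$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for $\e\le\e_0$ and $L\ge L_0(\e)$. Until Sec.~IV\,D none of $C$, $\e_0$, $L_0$ depends on $V$. We may thus assume that $V$ is bounded, because at fixed $L$ the eigenvalues for $\min(V,n)$ converge to those for $V$ by monotone convergence of forms.

A normalized vector of finite kinetic energy with definite particle number and total momentum is called \emph{homogeneous}. All ground states are chosen homogeneous. For such a vector, norms like $\|\psi_x\Phi\|$ do not depend on $x$, and we put $\langle O\rangle_\Phi=L^{-3}\langle\Phi,O\Phi\rangle$. We also abbreviate
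\[
\int_q=\int\frac{d^3q}{(2\pi)^3},\qquad\int_{12}=\int_{|k_1|,|k_2|\le1}\frac{d^3k_1\,d^3k_2}{(2\pi)^6}.
\]

\section{Pair correlations and dressed states; A connection to a weakly interacting gas:}

\subsection{The scattering solution and its properties:}

The vector function $F(r)=rf(|r|)$ solves $2\nabla^2F=VF$. We put $\phi=F-r$ and $\gamma=\frac13\int V|F|^2$. Both $f\ge0$ and $s^4f'$ increase with $s$. Hence $a\le\e$ and $1\ge\int_s^\infty f'\ge sf'(s)/3$, which gives
\begin{equation}\label{Fb}
|F|\le|r|,\qquad|\nabla F|\lesssim1,\qquad\int Vf\,d^3r=16\pi\int_0^\infty sf'\,ds\lesssim\e .
\end{equation}
The Fourier transform of $VF$ is $-iqG(q)$, and that of $\phi$ is $iqG(q)/2q^2$, where
\begin{equation}\label{Gexp}
G(q)=\int r^2Vf\,\frac{j_1(|q||r|)}{|q||r|}\,d^3r=8\pi a^3-\frac{q^2}{30}\int r^4Vf\,d^3r+O(\e^7q^4).
\end{equation}
The function $j_1(|y|)/|y|$ and all its derivatives are $O((1+y^2)^{-1})$. By Eq.~\eqref{Fb}, therefore,
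\begin{equation}\label{Gb}
|\partial^\alpha G(q)|\lesssim\frac{\e^{3+|\alpha|}}{1+\e^2q^2}.
\end{equation}
This bound makes all Riemann sums below converge uniformly in $V$. Plancherel's theorem gives
\begin{equation}\label{planch}
\int_q\frac{G^2}6=-\frac13\int VF\cdot\phi=8\pi a^3-\gamma,\qquad\int_q\frac{G^2}{6q^2}=\frac23\int|\phi|^2\lesssim\e^5 .
\end{equation}
It follows that for $|p|\le1$
\begin{equation}\label{tmat}
\mathsf t(p)\equiv p^2\Big[2G(p)-\gamma-{\rm PV}\!\int_q\frac{q^2G(q)^2}{6(q^2-p^2)}\Big]=8\pi a^3p^2-\frac{4\pi}3bp^4+O(\e^7).
\end{equation}
To see this, write $q^2/(q^2-p^2)=1+p^2/q^2+p^4/[q^2(q^2-p^2)]$. The first two terms give the stated result by Eqs.~\eqref{bdef}, \eqref{Gexp} and \eqref{planch}. The third contributes $O(\e^7)$, since ${\rm PV}\int_0^\infty dq/(q^2-p^2)=0$ and $|G(q)^2-G(p)^2|\lesssim\e^6\min(1,\e^2|q^2-p^2|)$.

\subsection{Pair operators:}

\subsubsection{Splitting of the interaction:}

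Fix a smooth radial function $0\le\chi\le1$ with $\chi=1$ for $|k|\le3$ and $\chi=0$ for $|k|\ge4$. Let $c_x$ and $l_x$ be the fields obtained from $\psi_x$ by the Fourier multipliers $\chi(k)$ and $\chi(k/2)$, and let $h_x=\psi_x-l_x$. Since $\|\psi(\varphi)\|=\|\varphi\|_2$, the fields $c_x$, $l_x$ and all their derivatives are bounded operators.

With $x=X+r/2$ and $y=X-r/2$ we define
\begin{equation}
P(X,r)=\psi_y\psi_x,\qquad B(X)=c_X\nabla c_X,\qquad D(X,r)=P(X,r)-F(r)\cdot B(X).
\end{equation}
The operator $c_yc_x$ is odd in $r$, and its linear Taylor term is $r\cdot B$. For a kernel $w$ we write
\begin{equation}
\Op[w]=\frac1{2L^3}\sum_{k_1+k_2=k_3+k_4}w\;a_{k_3}^\dag a_{k_4}^\dag a_{k_2}a_{k_1},
\end{equation}
and we put $p=(k_1-k_2)/2$, $q=(k_3-k_4)/2$ and $\chi_j=\chi(k_j)$. Inserting $P=D+F\cdot B$ in $\hat V$ gives the exact decomposition
\begin{gather}
H=H'+\cD,\qquad\cD=\frac12\iint VD^\dag D\,dX\,dr\ge0,\label{split}\\
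H'=H_0+\cG+\cG^\dag-\Op[\gamma\,q\cdot p\,\chi_1\chi_2\chi_3\chi_4],\nonumber\\
\cG=\frac12\iint VP^\dag F\cdot B\,dX\,dr=\Op[G(q)\,q\cdot p\,\chi_1\chi_2].\nonumber
\end{gather}
Let $\zeta(q)=\chi(q/10)$. We split $\cG=\cG_<+\cG_>$ by inserting $\zeta(q)$ and $1-\zeta(q)$ in the kernel. All momenta in $\cG_<$ are at most $44$. Both particles created by $\cG_>$ have momentum at least $26$.

\subsubsection{Rules of estimation:}

Let $w$ vanish unless $|k_1|,|k_2|\le44$, and regard it as a function of $(k_4,k_1,k_2)\in\mathbb R^9$. We say that it has \emph{size} $\kappa$ if its derivatives up to a fixed large order are $O(\kappa)$ in $L^2$. Fourier inversion gives
\begin{equation}\label{vertex}
\Op[w]=\int dz\,dz'\int_\Lambda dx\;\psi_x^\dag\,\psi^\dag\big(\varphi_{zz'}(\cdot-x)\big)\,\tilde c_{x+z'}\tilde c_{x+z}.
\end{equation}
Here $\varphi_{zz'}$ is periodized, and $\tilde c$ has a fixed smooth multiplier, supported in $|k|\le50$ and equal to one on the momenta $k_1,k_2$ that occur. If these are at most $4$ we take $\tilde c=l$. Plancherel's theorem and the Schwarz inequality give
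\begin{equation}\label{weight}
\int dz\,dz'\,\big\|(1+|y|+|z|+|z'|)^{10}\varphi_{zz'}(y)\big\|_{L^2(dy)}\lesssim\kappa .
\end{equation}
This weighted norm controls the $L^1$ and $L^2$ norms on $\Lambda$. Thus the three smeared fields in Eq.~\eqref{vertex} are bounded, and their contractions with other fields are integrable in the separation. In a commutator they cost a total factor $\kappa$, whether contracted or not. Only the point field $\psi_x^\dag$ has to be applied to the state.

We call $\Op[w]$ \emph{soft} if $w$ has size $\e^3$ and all four momenta are at most $44$. In that case $\psi_x^\dag$ may be replaced by $\tilde c_x^\dag$.

\subsection{The dressing transformation:}

We define
\begin{equation}
\cX=\Op[\mathsf x],\qquad\mathsf x=-\frac{(1-\zeta(q))\,G(q)\,q\cdot p}{2(q^2-p^2)}\,\chi_1\chi_2,\qquad\Psi_s=e^{s(\cX-\cX^\dag)}\Phi ,
\end{equation}
where $\Phi$ is homogeneous and $0\le s\le1$. Then $[H_0,\cX]=-\cG_>$. At fixed $N$ and $L$ the operators $\cX$ and $\cX^\dag$ are bounded on the Sobolev spaces of order $0$, $1$ and $2$, so the differentiations in $s$ below are legitimate.

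By Eq.~\eqref{Gb}, $\mathsf x$ has size $\e^{5/2}$ and $k_3\mathsf x$ has size $\e^{3/2}$. The point field of $\cX$ may be taken to be $h_x^\dag$. Extracting a factor $k_3$ from the kernel of $\cG_>$ represents it with the point field $\nabla h_x^\dag$ and size $\e^{3/2}$. Further, $[h_x,\cX^\dag]=[l_x,\cX]=0$. Since $\mathsf x$ is antisymmetric in $k_3,k_4$, the operator $T_x=[\psi_x,\cX]=[h_x,\cX]$ is twice the coefficient of $\psi_x^\dag$ in Eq.~\eqref{vertex}. Hence, for any vector $\Theta$,
\begin{equation}\label{Tb}
\|T_x\|\lesssim\e^{5/2},\qquad\|\nabla T_x\|\lesssim\e^{3/2},\qquad\|[l_y,\cX^\dag]\Theta\|\lesssim\e^{5/2}\sup_x\|h_x\Theta\| .
\end{equation}
The last bound also holds for $c_y$ and for the derivatives of $l_y$ and $c_y$.

To measure the distance of $\Phi$ from the Fermi sea $\Phi_0$, let $d_k=a_k$ for $|k|>1$ and $d_k=a_k^\dag$ for $|k|\le1$. We put
\begin{equation}
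\xi_k=k^2-1,\qquad\cT=\sum_k|\xi_k|d_k^\dag d_k,\qquad\cE(\Phi)=\langle\cT\rangle_\Phi .
\end{equation}
Duhamel's formula gives $\|O\Psi_s\|\le\|O\Phi\|+\int_0^1\|[O,\cX-\cX^\dag]\Psi_{s'}\|\,ds'$. With Eq.~\eqref{Tb} it yields
\begin{equation}\label{Kh}
\|h_x\Psi_s\|^2\le\|\nabla h_x\Psi_s\|^2\lesssim K\equiv\cE(\Phi)+\e^3 .
\end{equation}

\subsubsection{The effective Hamiltonian:}

Let $W=\Op[w]$ be the soft self-adjoint operator with kernel
\begin{gather}
w=q\cdot p\,\Big\{\zeta(q)G(q)\chi_1\chi_2+\zeta(p)G(p)\chi_3\chi_4-\Big[\gamma+\frac{J(p)+J(q)}2\Big]\chi_1\chi_2\chi_3\chi_4\Big\},\label{wdef}\\
J(p)=\int_{q'}\frac{(1-\zeta(q')^2)\,q'^2G(q')^2}{6(q'^2-p^2)} .\nonumber
\end{gather}
By Eq.~\eqref{planch}, $\gamma+J(p)=8\pi a^3+O(\e^5)$ for $|p|\le4$. We show that every homogeneous $\Phi$ satisfies
\begin{equation}\label{conj}
\big|\langle H'\rangle_{\Psi_1}-\langle H_0+W\rangle_\Phi\big|\lesssim\e^7+\e^4\cE(\Phi).
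\end{equation}

Write $H'=H_0+\cG_>+\cG_>^\dag+W_<$, where $W_<$ is soft. We have $\partial_s\langle H_0\rangle_{\Psi_s}=-\langle\cG_>+\cG_>^\dag\rangle_{\Psi_s}$ and $[\cG_>,\cX]=0$. A partial integration in $s$ then gives
\begin{equation}\label{duh}
\langle H'\rangle_{\Psi_1}=\langle H_0+W_<\rangle_\Phi+2\re\int_0^1\big\langle[s\cG_>^\dag+W_<,\cX]\big\rangle_{\Psi_s}ds .
\end{equation}
We normal order the commutators. The \emph{ladder term} is the one in which both creation operators of $\cX$ are contracted. In every other term we may, by antisymmetry, leave the point field $h_x^\dag$ of $\cX$ uncontracted. The same holds for the point field $\nabla h_{x'}$ of $\cG_>^\dag$. By the rules above and Eq.~\eqref{Kh}, these other terms contribute
\begin{equation}\label{nonladder}
O(\e^{3/2}\e^{5/2}K)\ \text{ to }\langle[\cG_>^\dag,\cX]\rangle_{\Psi_s},\qquad O(\e^3\e^{5/2}K^{1/2})\ \text{ to }\langle[Y,\cX]\rangle_{\Psi_s}\ \text{ for soft }Y .
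\end{equation}
Both are $O(\e^7+\e^4\cE(\Phi))$.

Only $\cG_>^\dag$ and $\cG_<^\dag$ have ladder terms. Up to a kernel whose size vanishes as $L\to\infty$, they are
\[
-\Op\Big[\chi_1\chi_2\chi_3\chi_4\;q\cdot p\int_{q'}\frac{\vartheta(q')\,q'^2G(q')^2}{6(q'^2-p^2)}\Big],
\]
with $\vartheta=(1-\zeta)^2$ and $\vartheta=\zeta(1-\zeta)$ respectively. These operators and their adjoints are soft and have no ladder term with $\cX$. By Eq.~\eqref{nonladder} we may therefore evaluate them in $\Phi$ instead of $\Psi_s$. Since $2\int_0^1[s(1-\zeta)^2+\zeta(1-\zeta)]\,ds=1-\zeta^2$, they add up to $W-W_<$ in Eq.~\eqref{duh}. This proves Eq.~\eqref{conj}.

\subsubsection{The dressed state at short distances:}

For a homogeneous $\Psi$ we define
\begin{equation}
\Delta(\Psi)=\int_{|r|<40\e}\|\nabla_rD(X,r)\Psi\|^2dr+\e^3\int_{|z-X|<40\e}\|\psi_zB(X)\Psi\|^2dz .
\end{equation}
The first term measures how far a close pair is from the scattering solution. The second measures the chance that a third particle is nearby. We show that
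\begin{equation}\label{Dsmall}
\Delta(\Psi_1)\lesssim\e^7\quad\text{if $\cE(\Phi)\lesssim\e^5$ and $\Phi$ has no particle with $|k|>44$.}
\end{equation}

The first assumption, Duhamel's formula and Eq.~\eqref{Tb} give
\begin{equation}\label{one}
\|h_x\Psi_s\|\lesssim\e^{5/2},\qquad\|\nabla h_x\Psi_s\|\lesssim\e^{3/2},\qquad\|\partial^\alpha(l_x-c_x)\Psi_s\|\lesssim\e^{5/2}.
\end{equation}
Since $c_X^2=0$, we have $c_zB(X)=(c_z-c_X)B(X)$. Therefore
\begin{equation}\label{third}
\|l_zB(X)\Psi_s\|+\|\psi_zB(X)\Psi_s\|\lesssim\e\qquad(|z-X|\le40\e),
\end{equation}
and the second term of $\Delta(\Psi_1)$ is $O(\e^8)$.

For the first term let $Z=\{h_y,T_x\}$, and decompose
\begin{equation}\label{four}
D=(l_yl_x-r\cdot B)+(Z-\phi\cdot B)+(h_yh_x-Z)+(l_yh_x-l_xh_y).
\end{equation}
It suffices to show that, for $|r|\le40\e$, the $r$-gradient of each bracket applied to $\Psi_1$ is $O(\e^2)$. By the second assumption in Eq.~\eqref{Dsmall}, a product of annihilation fields and their derivatives that contains an $h$ is $O(\e^{5/2})$ on $\Phi$. This bounds the initial terms in Duhamel's formula.

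(i) In the first bracket we replace $l$ by $c$ using Eq.~\eqref{one}. Taylor's theorem then gives $\|\nabla_r(c_yc_x-r\cdot B)\|\lesssim r^2$.

(ii) By Poisson summation, $Z$ is the sum over periodic images of
\[
L^{-3}\sum_{k_1,k_2}e^{i(k_1+k_2)\cdot X}\,\mathsf z(r)\,a_{k_2}a_{k_1},\qquad\mathsf z(r)=\int_qe^{iq\cdot r}\,\mathsf x .
\]
The operator $\phi\cdot B$ has the same form with $\mathsf z_0=\phi(r)\cdot ip\,\chi_1\chi_2$. Comparison of the Fourier transforms gives
\[
|\nabla_r(\mathsf z-\mathsf z_0)|\lesssim\int_q\frac{\e^3}{(1+q^2)(1+\e^2q^2)}\lesssim\e^2 ,
\]
and the same holds for all derivatives in $k_1,k_2$. The function $\mathsf z$ is the convolution of $VF$ with the Fourier transform of a fixed smooth symbol. It therefore decays rapidly with all derivatives for $|r|\ge1$, and the images are negligible. Hence $\|\nabla_r(Z-\phi\cdot B)\|\lesssim\e^2$. Moreover, for all $x,y$, the operator $Z$ and its first derivatives are superpositions of products $l_zl_{z'}$ with total weight $O(1)$.

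(iii) We have $[h_yh_x,\cX]=Z-T_xh_y+T_yh_x$. The $s$-derivative of $e^{-s(\cX-\cX^\dag)}(h_yh_x-sZ)\Psi_s$ thus has the norm of
\[
\big(T_yh_x-T_xh_y+s[Z,\cX^\dag]\big)\Psi_s .
\]
By Eqs.~\eqref{Tb} and \eqref{one}, this vector and its first derivatives in $x,y$ are $O(\e^4)$. So $(h_yh_x-sZ)\Psi_s$ and its first derivatives are $O(\e^{5/2})$ for all $x,y$. In particular, $\|h_y\nabla h_x\Psi_s\|\lesssim1$.

(iv) When the gradient falls on $l$, Eq.~\eqref{one} suffices. Otherwise we use
\[
[l_y\nabla h_x,\cX-\cX^\dag]=l_y\nabla T_x-[l_y,\cX^\dag]\nabla h_x .
\]
The second term is $O(\e^{5/2})$ on $\Psi_s$ by (iii) and Eq.~\eqref{Tb}. In the kernel $k_3\mathsf x$ of $\nabla T_x$ we drop $p^2$ from the denominator and replace both $k_3$ and $q$ by $-k_4$. By Eq.~\eqref{Gb} the change has size $\e^{5/2}$. The new kernel depends on $k_1,k_2$ only through $p\chi_1\chi_2$. Thus
\[
\partial_jT_x=\sum_i\psi^\dag\big(\varphi_{ji}(\cdot-x)\big)B_i(x)+O(\e^{5/2}),\qquad\|\varphi_{ji}\|_2\lesssim\e^{3/2},
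\]
where the creation operators anticommute with $l_y$. Equation~\eqref{third} gives $\|l_y\nabla T_x\Psi_s\|\lesssim\e^{5/2}$, and hence $\|l_y\nabla h_x\Psi_1\|\lesssim\e^{5/2}$. This completes the proof of Eq.~\eqref{Dsmall}.

\subsubsection{Restoring the core:}

The term $\cD$ need not be small in $\Psi_1$ when $V$ is large, and it is in general infinite for hard spheres. We show that nevertheless, for every homogeneous $\Psi$ and $0\le\mu\le2$,
\begin{equation}\label{core}
\Omega_L(\mu)\le\langle H'-\mu N\rangle_\Psi+C\Delta(\Psi).
\end{equation}

We use wave functions. For a pair $i<j$ with coordinates $X,r$, the identity $P=F\cdot B+D$ reads $\Psi=F(r)\cdot B_{ij}+D_{ij}$. Here $B_{ij}$ is independent of $r$ and $D_{ij}$ is odd in $r$. Let $\int'$ denote integration over all variables other than $r$. Then
\begin{equation}
L^3\langle H'-H_0\rangle_\Psi=\sum_{i<j}\int'I_{ij},\qquad I_{ij}=\int V\big(|\Psi|^2-|D_{ij}|^2\big)dr .
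\end{equation}
Call the pair \emph{crowded} if a third particle lies within $40\e$ of $X$. With norms taken over $|r|<40\e$, we have
\begin{equation}\label{book}
\sum_{i<j}\int'\Big\{\|\nabla_rD_{ij}\|^2+\frac{\|D_{ij}\|^2}{\e^2}+1_{\rm crowded}\Big(\|\nabla_r\Psi\|^2+\frac{\|\Psi\|^2}{\e^2}+|I_{ij}|\Big)\Big\}\lesssim L^3\Delta(\Psi).
\end{equation}
Indeed, the terms $\|\nabla_rD_{ij}\|^2$ and $\e^3\,1_{\rm crowded}|B_{ij}|^2$ are controlled by the definition of $\Delta$. The others follow from Eq.~\eqref{Fb} and the Poincar\'e inequality for odd functions. For $I_{ij}=2\re\bar B_{ij}\cdot\int VF\Psi\,dr-\gamma|B_{ij}|^2$ we also use $|\int VF\Psi\,dr|\lesssim\e^{3/2}\|\nabla_r\Psi\|$. This comes from $VF=2\nabla^2F$ by inserting a cutoff on the scale $\e$ and integrating by parts.

We next construct a contraction $M$ in the relative coordinate. Choose a radial cutoff $0\le\beta\le1$ with $\beta=1$ for $|r|\le\e$ and $\beta=0$ for $|r|\ge2\e$. Choose a radial $\sigma$ with $\sigma=1$ for $|r|\le2\e$, $\sigma=0$ for $|r|\ge3\e$, and
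\[
\int\sigma(1-\sigma)|F|^2=0 .
\]
Both can have gradients $O(1/\e)$. To obtain $\sigma$, take a cutoff that falls on $[5\e/2,3\e]$ and add a multiple of a bump supported in $[2\e,5\e/2]$. The multiple is bounded because $7/8\le f\le1$ there. Let $\Pi_0$ be the orthogonal projection onto the three components of $\sigma F$, and put
\begin{equation}
M=1-(1-\Pi_0)\beta(1-\Pi_0),\qquad M'=(1-M^2)^{1/2}.
\end{equation}
Then $0\le M\le1$, $M$ commutes with parity, and $M-1$ and $M'$ act only within $|r|<3\e$. Since $\Pi_0F=\sigma F$ and $\beta(1-\sigma)=0$, we have $MF=F$ and $M'F=0$.

Let $\mathsf q(u)=\int_{|r|<4\e}(2|\nabla u|^2+V|u|^2)$, and take norms in $r$ over this ball from now on. The function $Mu$ is the sum of $(1-\beta)(1-\Pi_0)u$, which vanishes on the support of $V$, and a vector of norm at most $2\|u\|$ in the range of $\Pi_0$. On that range $\mathsf q\lesssim\e^{-2}\|\cdot\|^2$, by Eq.~\eqref{Fb}. Thus for odd $u$, uniformly in $V$,
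\begin{equation}\label{Mcrude}
\mathsf q(Mu)\lesssim\|\nabla u\|^2 .
\end{equation}
Now let $u=F\cdot B+D$, with a constant vector $B$ and an odd function $D$. By the scattering equation, $F$ is $\mathsf q$-orthogonal to $(M-1)D$. Hence $\mathsf q(Mu)-\mathsf q(MD)=\mathsf q(u)-\mathsf q(D)$, and
\begin{equation}\label{Mfine}
\mathsf q(Mu)-2\|\nabla u\|^2\le\int V(|u|^2-|D|^2)+C\|\nabla D\|^2,\qquad\|M'u\|\le\|D\| .
\end{equation}

We modify $\Psi$ in two steps. The first removes triples. Let $\delta_i$ be the distance from particle $i$ to its second nearest neighbor. Let $\theta_i=\pi/2$ for $\delta_i\le20\e$ and $\theta_i=0$ for $\delta_i\ge21\e$, with linear interpolation. For a set $S$ of labels put
\[
\Theta_S=\prod_{i\in S}\sin\theta_i\prod_{i\notin S}\cos\theta_i,\qquad\Psi_S=\Theta_S\Psi .
\]
Then $\sum_S\Theta_S^2=1$ and $\sum_S|\nabla\Theta_S|^2=\sum_i|\nabla\theta_i|^2\lesssim\e^{-2}\#\{i:\delta_i<21\e\}$. A particle counted here forms a crowded pair with its nearest neighbor. By Eq.~\eqref{book}, with norms over all variables,
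\begin{equation}\label{ims}
\sum_S\|\nabla\Psi_S\|^2-\|\nabla\Psi\|^2=\sum_S\|\Psi\nabla\Theta_S\|^2\lesssim L^3\Delta,\qquad\sum_S|S|\,\|\Psi_S\|^2\lesssim L^3\Delta .
\end{equation}

The second step acts on pairs. A pair outside $S$ is \emph{close} if $|r|<4\e$. On the support of $\Psi_S$ the close pairs are disjoint, and their centers are at least $16\e$ from each other and from all other particles. Changing their relative coordinates within $|r|<4\e$ creates no new close pair. The support is therefore covered by disjoint regions, labeled by the set of close pairs. Each region is a product of balls in the relative coordinates with a set in the remaining variables.

In each region we apply $M'$ to a subset $S'$ of the close pairs and $M$ to the others. For fixed $S$ and $S'$ the result is
\[
\Psi_{S,S'}=\prod_{ij\in S'}M'_{ij}\;\sum_{S''}\prod_{ij\in S''}(M_{ij}-1)\,\Psi_S ,
\]
where $S''$ runs over the sets of disjoint pairs of the particles not in $S$ or $S'$. This function is antisymmetric and has finite kinetic energy in those particles. We trace out the particles in $S$ and $S'$ and sum over $S$ and $S'$. Since $M^2+M'^2=1$, we obtain a density matrix of trace one on the fermionic Fock space.

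The operators $M$ and $M'$ of a pair commute with derivatives in all variables other than its relative coordinate. Only close pairs interact. The energy of the new state is therefore at most
\begin{equation}\label{newen}
\sum_S\|\nabla\Psi_S\|^2+\sum_{i<j}\int'\sum_{S\not\ni i,j}\big[\mathsf q(M_{ij}\Psi_S)-2\|\nabla_r\Psi_S\|^2\big].
\end{equation}
For a pair that is not crowded, $\theta_i=\theta_j=0$ and $\Theta_S$ is independent of $r$. By Eq.~\eqref{Mfine} the inner sum is then at most $I_{ij}+C\|\nabla_rD_{ij}\|^2$. For a crowded pair, Eq.~\eqref{Mcrude} bounds it by $C\|\nabla_r\Psi\|^2+C\sum_{S\not\ni i,j}\|\Psi\nabla_r\Theta_S\|^2$. As close pairs are disjoint, the last terms add up to at most a constant times the localization error in Eq.~\eqref{ims}. Thus, by Eq.~\eqref{book}, the expression \eqref{newen} is at most $L^3[\langle H'\rangle_\Psi+C\Delta]$.

The mean number of discarded particles is $O(L^3\Delta)$, by Eqs.~\eqref{book}, \eqref{Mfine} and \eqref{ims}. The variational principle now gives Eq.~\eqref{core}.

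\section{Ground-state energy and quasi-particle spectrum:}

\subsection{Lowest order; control of fluctuations:}

We fix $\mu=e_*'(\rho)=1+16a^3/15\pi+O(\e^5)$ and put $\lambda=\e^3$. Normal ordering in the operators $d_k$ gives
\begin{equation}\label{wick}
H_0+W-\mu N=L^3E_1+\cT+W_2+W_4 ,
\end{equation}
where $W_2$ is quadratic and $W_4$ is quartic. As $L\to\infty$,
\begin{equation}\label{E1}
E_1\to\frac35\rho-\mu\rho+\int_{12}p^2\,[2G(p)-\gamma-J(p)] .
\end{equation}
The coefficient of $d_k^\dag d_k$ in $W_2$ is $\pm(\Sigma_k+1-\mu)$, where $\Sigma_k=2L^{-3}\sum_{|k'|\le1}w|_{q=p}$ and $p=(k-k')/2$. We have $\Sigma_k=O(\lambda)$ for all $k$. For $|k|\le3$ the diagonal kernel is $8\pi a^3p^2+O(\e^5)$, so
\begin{equation}\label{Sigma}
\Sigma_k=4\pi a^3\rho\Big(k^2+\frac35\Big)+O(\e^5),\qquad\Sigma_k+1-\mu=\frac{2a^3}{3\pi}\,\xi_k+O(\e^5).
\end{equation}

Let $d$ and $d'$ be any operators of the form $L^{-3/2}\sum_{|k|\le50}m(k)d_k$ with $|m|\le1$. They are bounded. For homogeneous $\Phi$ and $\tau=(\cE(\Phi)+\lambda^2)^{1/2}$ we have
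\begin{equation}\label{dd}
\|d\Phi\|\lesssim\tau^{1/2},\qquad\|d\,d'\Phi\|\lesssim\tau\cL .
\end{equation}
For the first bound, note that $\|d\Phi\|^2=L^{-3}\sum|m|^2\|d_k\Phi\|^2$ and split the sum at $|\xi_k|=\tau$. For the second, divide the modes into the shells $|\xi_k|\le\lambda$ and $2^{j-1}\lambda<|\xi_k|\le2^j\lambda$, of which there are $O(\cL)$. The part of $d$ in shell $j\ge0$ has norm $O((2^j\lambda)^{1/2})$, and on $\Phi$ it is $O(\tau(2^j\lambda)^{-1/2})$. Anticommuting the field with the larger index to the right bounds $\|dd'\Phi\|$ by $C\tau\sum_{i\le j}2^{(i-j)/2}\lesssim\tau\cL$. Only the modes $|k|\le50$ of $\cE$ enter this argument.

Let $Q$ be the part of $W_4$ with four creation operators. By Eq.~\eqref{vertex}, $W_4$ is a superposition, with weight $O(\lambda)$ per volume, of products of four fields of the above form or their adjoints. Equations~\eqref{Sigma} and \eqref{dd} give
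\begin{equation}\label{fluct}
|\langle Q\rangle_\Phi|\lesssim\lambda\tau\cL,\qquad|\langle W_2+W_4-Q-Q^\dag\rangle_\Phi|\lesssim\lambda\tau^{3/2}\cL+\lambda\tau^2\cL^2+\e^5\tau .
\end{equation}
In particular, for $0\le t\le1$,
\begin{equation}\label{coerc}
\langle\cT+t(W_2+W_4)\rangle_\Phi\ge\tfrac12\cE(\Phi)-C\lambda^2\cL^2 .
\end{equation}

\subsection{Second order:}

Let $L^3E(t)$ be the lowest eigenvalue of $\cT+t(W_2+W_4)$, with ground state $\Phi$. The trial state $\Phi_0$ shows that $E(t)\le0$. Hence $\tau\lesssim\lambda\cL$ by Eq.~\eqref{coerc}. The function $E$ is concave and $E(0)=0$. The Hellmann--Feynman theorem and Eq.~\eqref{fluct} give, for almost every $t$,
\begin{equation}\label{HF}
E'(t)=2\re\langle Q\rangle_\Phi+O(\e^7).
\end{equation}

We evaluate $\langle Q\rangle_\Phi$ from the stationarity of $\Phi$. Let $Q(u)=e^{-u\cT}Qe^{u\cT}$ for $0\le u\le U=1/\lambda$. Each of its fields carries a factor $e^{-u|\xi_k|}$ and has norm $O((1+u)^{-1/2})$. We have $[\cT,\int_0^UQ(u)\,du]=Q-Q(U)$, and commutators with the Hamiltonian have zero expectation in $\Phi$. Therefore
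\begin{equation}\label{stat}
\langle Q\rangle_\Phi=-t\int_0^U\langle[W_2+W_4,Q(u)]\rangle_\Phi\,du+O(\lambda U^{-2}).
\end{equation}
Every term of the normal-ordered commutator, except the fully contracted one, is $O(\lambda^2\tau^{1/2}/(1+u))$. There are three cases.

The commutator with $W_2$ inserts a multiplier $O(\lambda)$ in one field, and Eq.~\eqref{dd} applies directly. In a term with one contraction with $W_4$, the contraction is a convolution with a bounded Fourier multiplier, and so is a bounded operator on $L^2(\Lambda)$. The three remaining fields of $Q(u)$, acting to the left, give $O(\tau^{1/2}/(1+u))$. In a term with two or three contractions, the product of two contraction kernels has integral $O(1/(1+u))$ by the Schwarz inequality. A remaining field of $Q(u)$ gives $O(\tau^{1/2})$.

After integration over $u$ these terms are $O(\lambda^{5/2}\cL^{3/2})$, which is $O(\e^7)$. The fully contracted term is $\langle Q^\dag Q(u)\rangle_{\Phi_0}$. Its limit as $L\to\infty$ is $O(\lambda^2(1+u)^{-3})$, as is seen by bounding two contractions in $L^2$ and two in $L^\infty$. We may thus extend its integral to infinity. Writing $n_j$ for the indicator of $|k_j|\le1$, we obtain $\langle Q\rangle_\Phi=tE_2+O(\e^7)$ with
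\begin{equation}\label{E2}
E_2=-\int_{12}\int_q(1-n_3)(1-n_4)\frac{w^2}{2(q^2-p^2)} .
\end{equation}
The same estimate shows that $n_1n_2(1-n_3)(1-n_4)/(q^2-p^2)$ is locally integrable. Integration of Eq.~\eqref{HF} gives
\begin{equation}\label{soft}
L^{-3}\inf{\rm spec}\,(H_0+W-\mu N)=E_1+E_2+O(\e^7).
\end{equation}

\subsection{Thermodynamic limit; calculation of the energy:}

\subsubsection{Upper and lower bounds:}

A ground state $\Phi$ of $H_0+W-\mu N$ has $\cE(\Phi)\lesssim\lambda^2\cL^2$. It has no particle with $|k|>44$, because these modes do not interact and cost positive energy. Equations~\eqref{core}, \eqref{Dsmall}, \eqref{conj} and \eqref{soft} therefore give $\Omega_L(\mu)\le E_1+E_2+C\e^7$.

Conversely, write a ground state of $H-\mu N$ as $\Psi=e^{\cX-\cX^\dag}\Phi$. By Eqs.~\eqref{split} and \eqref{conj},
\[
\Omega_L(\mu)\ge\langle H_0+W-\mu N\rangle_\Phi+\langle\cD\rangle_\Psi-C\e^7-C\e^4\cE(\Phi).
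\]
Together with Eq.~\eqref{coerc} and the upper bound, this first shows that $\cE(\Phi)\lesssim\lambda^2\cL^2$. The last term is then negligible, and Eq.~\eqref{soft} gives
\begin{equation}\label{both}
\Omega_L(\mu)=E_1+E_2+O(\e^7),\qquad\langle\cD\rangle_\Psi\lesssim\e^7,\qquad\cE(\Phi)\lesssim\e^6\cL^2 .
\end{equation}

\subsubsection{Evaluation of the coefficients:}

For $|k_1|,|k_2|\le1$, Eq.~\eqref{wdef} gives $w=\zeta(q)G(q)\,q\cdot p+O(\e^5)$. We insert this in Eq.~\eqref{E2}, at a cost $O(\e^8)$, and add Eq.~\eqref{E1}. Since $n_3=n_4=0$ wherever $\zeta\ne1$, the cutoff $\zeta$ cancels:
\begin{equation}\label{BG}
E_1+E_2+\mu\rho=\frac35\rho+\int_{12}\mathsf t(p)+\int_{12}{\rm PV}\!\int_q(n_3+n_4-n_3n_4)\frac{G(q)^2(q\cdot p)^2}{2(q^2-p^2)}+O(\e^7).
\end{equation}
The averages of $p^2$ and $p^4$ over two Fermi balls are $3/10$ and $9/70$, and $\rho=1/6\pi^2$. By Eq.~\eqref{tmat},
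\begin{equation}\label{first}
\int_{12}\mathsf t(p)=\rho\Big(\frac{2a^3}{5\pi}-\frac{b}{35\pi}\Big)+O(\e^7).
\end{equation}

In the last integral of Eq.~\eqref{BG} we define the principal value by the restriction $|q^2-p^2|>\delta$. The occupation factor equals $\zeta-\zeta(1-n_3)(1-n_4)$. So, with $G^2$ omitted, the $q$-integral is bounded uniformly in $\delta$ by an integrable function of $k_1,k_2$. Since $G(q)^2-G(p)^2=O(\e^8|q^2-p^2|)$, we may replace $G$ by $8\pi a^3$ at a cost $O(\e^8)$. The term $n_3n_4$ is then odd under $p\leftrightarrow q$ and drops out. With $u=k_1-k_3$ and $v=k_2-k_3$, what remains is $a^6I/8\pi^7$, where
\[
I={\rm PV}\!\int\frac{(u^2-v^2)^2}{16\,u\cdot v}={\rm PV}\!\int\frac{u^2(u^2-v^2)}{8\,u\cdot v}
\]
and $k_1,k_2,k_3$ range over the unit ball.

Let $x,y,z$ be the components of $k_3,k_2,k_1$ along $u$, and let $t=z-x=|u|$. The common transverse part of $k_1$ and $k_3$ lies in a disk of squared radius $A=1-\max(x^2,z^2)$. The transverse integrations give
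\[
I=\frac{\pi^3}2\int_{-1}^1dx\int_x^1dz\;t^3A\;{\rm PV}\!\int_{-1}^1dy\,\frac{1-y^2}{y-x}\Big[t^2-(y-x)^2-\frac{A+1-y^2}2\Big].
\]
The $y$-integral equals $[t^2-(A+1-x^2)/2]\,g(x)+2x$, where
\[
g(x)=-2x-(1-x^2)\ln\frac{1+x}{1-x}.
\]
The resulting integrand is even under $(x,z)\to(-x,-z)$, so we may integrate over $0\le x\le1$, $-1\le z\le1$ instead. The $z$-integration gives $I=\frac{\pi^3}2\int_0^1(m_1g+2xm_0)\,dx$ with
\[
m_0=-\frac45x-\frac43x^3+\frac{32}{15}x^6,\qquad
m_1=\frac2{35}x-\frac{28}{15}x^3-2x^5-\frac{16}5x^6+\frac{736}{105}x^8 .
\]
We have $\int_0^12xm_0\,dx=-8/15$. For $n=1,3,5,6,8$ the moments $\int_0^1x^ng\,dx$ are
\[
-1,\qquad-\frac59,\qquad-\frac{17}{45},\qquad-\frac{53}{189}-\frac{4\ln2}{63},\qquad-\frac{133}{594}-\frac{4\ln2}{99}.
\]
Summation yields
\begin{equation}\label{second}
I=\frac{\pi^3}{2}\Big(\frac{16528}{31185}-\frac{832\ln2}{10395}\Big),\qquad\frac{a^6I}{8\pi^7}=\rho\,a^6\,\frac{2066-312\ln2}{10395\pi^2}.
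\end{equation}

Equations~\eqref{both}--\eqref{second} show that $\Omega(\mu)=e_*(\rho)-\mu\rho+O(\e^7)$ at $\mu=e_*'(\rho)$. By scaling, the same holds at every density $\rho'\in[\rho/2,2\rho]$. On this interval $e_*$ is uniformly convex. For $\mu'=e_*'(\rho')$ we therefore have
\[
\Omega(\mu')+\mu'\rho\le e_*(\rho)-C^{-1}(\rho-\rho')^2+C\e^7,
\]
with equality up to $O(\e^7)$ at $\rho'=\rho$. Since $\Omega$ is concave, the supremum in Eq.~\eqref{legendre} is attained in this range. This proves Theorem~1.

\subsection{Calculation of the quasi-particle spectrum:}

We now assume $V\le v_0\e^{-2}$ and let constants depend on $v_0$. The ground state $\Psi=e^{\cX-\cX^\dag}\Phi$ satisfies Eq.~\eqref{both}, and hence Eq.~\eqref{one}.

The commutator of $\sum_{|k|\le50}\xi_ka_k^\dag a_k$ with $\cX$ inserts a bounded multiplier in one of the four fields. Its expectation in $\Psi_s$ is thus $O(\e^{5/2}\|h_x\Psi_s\|)=O(\e^5)$. The modes $|k|\le50$ therefore contribute $O(\e^5)$ to $\cE(\Psi)$, and Eq.~\eqref{dd} holds for $\Psi$ with $\tau=\e^{5/2}$.

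\subsubsection{Local bounds at low energy:}

Let $\Pi$ be the spectral projection on $\cK\le10$. For normalized $\Theta=\Pi\Theta$ and any unit cubes $\square$, $\square'$ we claim that
\begin{gather}
\int_\square\big(\|\psi_x\Theta\|^2+\|\nabla\psi_x\Theta\|^2\big)dx\lesssim1,\qquad\int_\square\int_{\square'}\|\psi_y\psi_x\Theta\|^2dx\,dy\lesssim1,\label{loc1}\\
\int_\square dX\int V(r)\|P(X,r)\Theta\|^2dr\lesssim\e^3 .\label{loc2}
\end{gather}
The proof uses a differential inequality of the type introduced in Ref.~\cite{HO}. For $n=1,2$ let $u$ be the sequence of vectors $u_j=\psi_{x_n}\cdots\psi_{x_1}(\cK/20)^j\Theta$, $j\ge0$. Commuting $\cK$ through the fields gives
\[
(\cK-\nabla^2-n\mu+V_n)\,u_j=20\,u_{j+1}.
\]
Here $\nabla^2$ acts on $x_1,\dots,x_n$, and $V_n\ge0$ is the interaction energy involving these points. Hence $\re\langle u,-\nabla^2u\rangle\le C\|u\|^2$ pointwise.

Let $g=\prod_ie^{-|x_i-z_i|}$, with arbitrary centers $z_i$. Partial integration gives $\int\|\nabla(gu)\|^2\lesssim\int\|gu\|^2$. At least half of $\int\|gu\|^2$ thus comes from momenta in a fixed ball, which contains $O(L^{3n})$ modes. Each Fourier coefficient is a product of $n$ annihilation operators of norm $O(L^{-3/2})$ applied to a sequence of norm $O(1)$. So $\int\|gu\|^2\lesssim1$, which proves Eq.~\eqref{loc1}.

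For $n=2$ let $m(s)^2$ be the integral of $e^{-2|X-z|}\|u\|^2$ over $X$ and over the directions of $r$, at $|r|=s$. Since $u$ is odd in $r$, its squared angular momentum is at least $2$. We use $\nabla^2=2\nabla_r^2+\frac12\nabla_X^2$, integrate by parts in $X$, and apply Kato's inequality. With a constant $\kappa$ this gives
\[
m''+\frac2sm'\ge\Big(\frac2{s^2}-\kappa^2\Big)m .
\]
For $j(s)=j_1(\kappa s)$, the Wronskian $s^2(m'j-mj')$ is then nondecreasing on $(0,1/\kappa)$. If it were negative somewhere, $m$ would diverge at $s=0$. This is impossible, since $u$ has square-integrable second derivatives. Hence $m/j$ is nondecreasing, and Eq.~\eqref{loc1} gives $m(s)\lesssim s$ for $s\le1/2\kappa$. This proves Eq.~\eqref{loc2}.

For a function $\varphi$ let $|\varphi|_*=\sum_\square\|\varphi\|_{C^1(\square)}$, summed over a covering by unit cubes. We have
\begin{equation}\label{comm}
[\hat V,\psi^\dag(\varphi)]=\frac12\iint VP^\dag\,\big(\varphi(x)\psi_y-\varphi(y)\psi_x\big)\,dX\,dr .
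\end{equation}
By Eq.~\eqref{loc1}, the last bracket applied to $\Theta$ is $O(|r|)$ in $L^2(\square)$, with constants that sum to $O(|\varphi|_*)$. Also $\int r^2V\lesssim\e^3$. Let $O$ be a normal-ordered product of at most three fields whose functions $\varphi_i$ have $\|\varphi_i\|_2\le1$ and momenta at most $50$. The Schwarz inequality in each cube and Eq.~\eqref{loc2} give
\begin{equation}\label{VO}
\|\Pi[\hat V,O]\Pi\|\lesssim\e^3\max_i|\varphi_i|_* .
\end{equation}
Here the spectator fields do no harm. By normal ordering, those on the side of $P^\dag$ commute with it. Those on the other side preserve the first bound of Eq.~\eqref{loc1}. The commutators with annihilation operators are treated by taking adjoints.

\subsubsection{Equation of motion of the dressed field:}

Write $a_k^+=a_k^\dag$ and $a_k^-=a_k$. Let $\eta$ be the function with Fourier transform $\hat\eta(k)=\chi(3k/2)$. Then $\hat\eta=1$ for $|k|\le2$, and $\chi\hat\eta=\hat\eta$. For operators $O_k$ that change the total momentum by $\pm k$ we put $O[\eta]=L^{-3/2}\sum_k\hat\eta(k)O_k$. By orthogonality,
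\begin{equation}\label{ortho}
\|O[\eta]\Psi\|^2=L^{-3}\sum_k\hat\eta(k)^2\|O_k\Psi\|^2 .
\end{equation}
The dressed fields are $\tilde a_k^-=a_k$ and $\tilde a_k^+=a_k^\dag+[\cX,a_k^\dag]$. For $|k|\le3$ they obey
\begin{gather}
[H,\tilde a_k^\pm]=\pm k^2\tilde a_k^\pm+[\cG_<,a_k^\pm]+\cR_k^\pm,\label{eom}\\
\cR_k^-=[\hat V-\cG,a_k],\qquad\cR_k^+=[\hat V-\cG,a_k^\dag]+[\hat V,[\cX,a_k^\dag]].\nonumber
\end{gather}
We show that
\begin{equation}\label{rem}
\|\Pi\,\cR^\pm[\eta]\Psi\|\lesssim\e^{9/2},\qquad\|\Pi(\tilde a^\pm-a^\pm)[\eta]\Psi\|\lesssim\e^{5/2}.
\end{equation}

Note that $\hat V-\cG=\frac12\iint VP^\dag D$. For the lower sign, the argument that gave Eq.~\eqref{VO} applies with $D\Psi$ in place of $P\Psi$. It gives the bound $C\e^{3/2}\langle\cD\rangle_\Psi^{1/2}\lesssim\e^5$, by Eq.~\eqref{both}.

For the upper sign let $\cX'=[\cX,\psi^\dag(\eta)]$. By Eq.~\eqref{vertex}, it is a superposition of products $\psi_{x'}^\dag\psi^\dag(\varphi)\,l$ with a rapidly decreasing weight of total mass $O(\e^{5/2})$. Letting $\psi_{x'}^\dag$ act to the left and using Eq.~\eqref{loc1} gives the second bound in Eq.~\eqref{rem}.

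Let $T'_x=\{T_x,\psi^\dag(\eta)\}$. Then $[P,\cX']=[Z,\psi^\dag(\eta)]+T'_x\psi_y-T'_y\psi_x$, so that
\begin{equation}\label{Rplus}
\cR^+[\eta]=\frac12\iint V\Big\{P^\dag\Big([D+Z,\psi^\dag(\eta)]+T'_x\psi_y-T'_y\psi_x\Big)+[P^\dag,\cX']P\Big\}\,dX\,dr .
\end{equation}
We decompose
\[
D+Z=(P-c_yc_x)+(c_yc_x-r\cdot B)+(Z-\phi\cdot B).
\]
The commutator of the first part with $\psi^\dag(\eta)$ is $\eta(x)(\psi_y-c_y)-\eta(y)(\psi_x-c_x)$. On $\Psi$ it is $O(|r|\e^{3/2})$, by Eq.~\eqref{one}. The other two parts vanish at $r=0$, so for $|r|\le\e$ their kernels are $O(\e^3)$ by (i) and (ii) of Sec.~III\,C\,2. Also $\|T'_x\|\lesssim\e^{5/2}$. In each case the contraction with $\eta$ supplies a factor $(1+|X|)^{-4}$.

The large round bracket in Eq.~\eqref{Rplus} is therefore $O(\e^{5/2}(1+|X|)^{-4})$ on $\Psi$. By Eq.~\eqref{loc2} and $\int V\lesssim\e$, it contributes $O(\e^{3/2}\e^{1/2}\e^{5/2})$.

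In $[P^\dag,\cX']$ the field $l$ is contracted with one field of $P^\dag$. Two point creation fields remain, and on the range of $\Pi$ they are controlled by the second bound of Eq.~\eqref{loc1}. This term contributes at most $C\e^{5/2}\int V\|P\Psi\|\,dr\lesssim\e^{9/2}$. This proves Eq.~\eqref{rem}.

\subsubsection{Quasi-particle operators:}

We separate the mean field in Eq.~\eqref{eom} by writing
\[
[\cG_<,a_k^\pm]=\pm\Sigma'_ka_k^\pm+Y_k,\qquad\Sigma'_k=\frac2{L^3}\sum_{|k'|\le1}p^2G(p)=\omega_k-k^2+O(\e^5).
\]
The operator $Y_k$ is then cubic and normal ordered in the $d$'s. It is of the same order as the shift, but it oscillates and can be averaged out. Let $t_0=1/\e$ and $Y_k(t)=e^{\mp itk^2}e^{itH_0}Y_ke^{-itH_0}$. We define
\begin{equation}
A_k^\pm=\tilde a_k^\pm+S_k,\qquad S_k=i\int_0^{t_0}\Big(1-\frac t{t_0}\Big)Y_k(t)\,dt,\qquad\bar Y_k=\frac1{t_0}\int_0^{t_0}Y_k(t)\,dt .
\end{equation}
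Partial integration gives $[H_0,S_k]\mp k^2S_k=\bar Y_k-Y_k$. Hence
\begin{equation}\label{Aeq}
[H,A_k^\pm]\mp\omega_kA_k^\pm=\cR_k^\pm+\bar Y_k+[\hat V,S_k]\pm(k^2+\Sigma'_k-\omega_k)a_k^\pm\mp(\omega_k-k^2)(A_k^\pm-a_k^\pm).
\end{equation}

The operator $Y[\eta]$ is a superposition, of weight $O(\e^3)$, of products of the kind allowed in Eq.~\eqref{VO}. Free evolution preserves $\|\varphi_i\|_2$ and increases $\|(1+x^2)\varphi_i\|_2$ by at most a factor $C(1+t)^2$. By the Schwarz and Sobolev inequalities, functions of bounded momentum satisfy $|\varphi|_*\lesssim\|\varphi\|_2^{1/4}\|(1+x^2)\varphi\|_2^{3/4}$. Thus $|\varphi_i|_*\lesssim(1+t)^{3/2}$. At fixed $t$ the phase $e^{\mp itk^2}$ can be dropped, by Eq.~\eqref{ortho}. We obtain
\begin{equation}\label{Sb}
\|S[\eta]\Psi\|\lesssim\e^3t_0=\e^2,\qquad\|\Pi[\hat V,S[\eta]]\Psi\|\lesssim\e^6t_0^{5/2}=\e^{7/2}.
\end{equation}

It remains to bound $\bar Y$. On the Fermi sea, $Y_k(t)$ creates three excitations with the phase $e^{2it(q^2-p^2)}$. In a bounded region the set $|q^2-p^2|\le\delta$ has measure $O(\delta)$. Integrating over the three independent momenta, which are bounded, we find
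\[
\|\bar Y[\eta]\Phi_0\|^2\lesssim\e^6\int\min\big(1,\,t_0^{-2}(q^2-p^2)^{-2}\big)\lesssim\e^6/t_0=\e^7 .
\]
To pass from $\Phi_0$ to $\Psi$, write the squared norm as a double time average. By momentum conservation, both phases can be moved into one factor. This replaces $\eta$ there by a function of $L^1$ norm $O(t_0^{3/2})$. We obtain a superposition, of weight $O(\e^6t_0^{3/2})$, of expectations of products of two, four or six fields. By Wick's theorem and Eq.~\eqref{dd}, each differs from its value in $\Phi_0$ by $O(\e^{5/2}\cL)$. Therefore
\begin{equation}\label{Yb}
\|\bar Y[\eta]\Psi\|^2\lesssim\e^7\cL .
\end{equation}

The operator $A_k^\pm$ changes $N$ by $\pm1$, and $\cK\Psi=0$. Equations~\eqref{rem} and \eqref{Aeq}--\eqref{Yb} thus give
\begin{gather}
L^{-3}\sum_{|k|\le2}\|\Pi(\mu\pm\cK-\omega_k)A_k^\pm\Psi\|^2\lesssim\e^7\cL,\label{qp1}\\
L^{-3}\sum_{|k|\le2}\|\Pi(A_k^\pm-a_k^\pm)\Psi\|^2\lesssim\e^4 .\label{qp2}
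\end{gather}
In this sense $A_k^+$ creates, and $A_k^-$ removes, a quasi-particle of energy $\omega_k$.

\subsubsection{The spectral function:}

The weight outside the range of $\Pi$ is controlled by the sum rule
\[
L^{-3}\sum_k\hat\eta^2\,\big\langle a_k^\pm\Psi,\big(\cK\mp(k^2-\mu)\big)a_k^\pm\Psi\big\rangle=\big\langle a^\pm[\eta]\Psi,[\hat V,a^\pm[\eta]]\Psi\big\rangle .
\]
The right side is $O(\e^3)$ by Eqs.~\eqref{loc1}--\eqref{comm}. For the upper sign one uses here $P\psi^\dag(\eta)=\psi^\dag(\eta)P+\eta(x)\psi_y-\eta(y)\psi_x$. The range of $\Pi$ contributes $O(\e^3)$ to the left side, by Eq.~\eqref{VO}. On its complement $\cK\mp(k^2-\mu)\ge1$ for all $k$ in the support of $\hat\eta$. Hence
\begin{equation}\label{tail}
L^{-3}\sum_{|k|\le2}\|(1-\Pi)a_k^\pm\Psi\|^2\lesssim\e^3 .
\end{equation}
Finally, the component of $a_k^\pm\Psi$ on which $|\mu\pm\cK-\omega_k|>\Gamma$ has norm at most
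\[
\|(1-\Pi)a_k^\pm\Psi\|+\|\Pi(A_k^\pm-a_k^\pm)\Psi\|+\Gamma^{-1}\|\Pi(\mu\pm\cK-\omega_k)A_k^\pm\Psi\| .
\]
We square this, sum over $k$ and both signs, and use Eqs.~\eqref{qp1}--\eqref{tail}. This proves Theorem~2.

\section{Conclusion}

We have derived the ground-state energy and the quasi-particle spectrum of the dilute single-component Fermi gas from its microscopic Hamiltonian, with errors that are uniform in the volume. The four-term expansion \eqref{estar} holds for all repulsive radial potentials of finite range, hard spheres included. The relative accuracy to which the energy is known improves from order $\e^{3+3/10}\cL$ to $\e^7$. This is the order at which the $f$-wave scattering length and the next $p$-wave parameter are expected to enter.

For bounded potentials the spectral weight lies on the curve \eqref{omega}. The constant shift $2\rho g$ of Ref.~\cite{GSR} is replaced by a momentum-dependent one. Its value at the Fermi surface is absorbed in the chemical potential and does not open a gap at this order. Its curvature corresponds to the effective mass $m/m^*=1+2(k_Fa)^3/3\pi$ of Fermi-liquid theory \cite{DZ}.

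Theorem~2 is an average over momenta and has a resolution of order $\e^{7/2}\cL^{1/2}k_F^2$. It does not determine the quasi-particle lifetime, and it does not exclude a much smaller pairing gap. Its extension to hard spheres, and the extension of both theorems to attractive interactions, remain open.

\end{document}
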